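\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mrm}[1]{\mathrm{#1}}
\newcommand{\Lotimes}{\overset{\mathrm{L}}{\otimes}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Bal}{Bal}
\DeclareMathOperator{\M}{Mod}
\DeclareMathOperator{\mhm}{MHM}
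\DeclareMathOperator{\Conv}{Conv}

\title[Hodge theory, weight polytopes, and the Orbit Method]{Hodge theory, weight polytopes, and the Orbit Method for Harish-Chandra modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a form of the Orbit Method that applies to every irreducible representation of a real reductive group with real infinitesimal character $\lambda$. The classical objects are $K$-equivariant coherent sheaves on the Springer preimage of the $K$-nilpotent cone. They are subject to a single condition: the weights of their syzygies must lie in the polytope $\lambda+\Conv(W\rho)$. We show that the Hodge associated graded is a bijection from irreducible Harish-Chandra sheaves to the simple objects of this category. For linear groups, the bijection comes from an equivalence of abelian and derived categories. We also show that the Hodge filtration is the only good filtration satisfying the polytope condition. As a consequence, we obtain a description of the unitary dual at real infinitesimal character that involves only coherent sheaves.
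\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Orbit Method asks for a classification of the representations of a Lie group by classical data: equivariant bundles on Lagrangians in its phase spaces, subject to an integrality condition. For a real reductive group $G_{\mb R}$, it has been made precise mainly for unipotent representations. Davis and Mason-Brown \cite{DMB} showed that, for a large class of these, the associated graded of the Hodge filtration of Schmid and Vilonen \cite{SV} is the space of sections of the vector bundle that the Orbit Method predicts. For a general irreducible representation no such description holds, and the associated graded can have torsion.

In this paper, we show that an exact correspondence nevertheless exists for \emph{all} irreducible representations with real infinitesimal character. Two changes are needed. One must work on the Springer resolution, and one must replace the integrality condition, which is an equation, by a system of inequalities.

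\subsection{Balanced sheaves and the Orbit Method}

Let $G$ be a connected complex reductive group, and let $G_{\mb R}$ be a finite cover of an open subgroup of a real form of $G$. Let $\theta$ be a Cartan involution and $K$ the complexification of the corresponding maximal compact subgroup. We say that $G_{\mb R}$ is \emph{linear} if $K=G^\theta$. Write $\mc B$ for the flag variety, $\mf h$ for the abstract Cartan subalgebra, $W$ for the Weyl group, and $\mf h^*_{\mb R}$ for the real span of the character lattice. Our conventions are those of \cite{DMB}: the positive roots are the weights of the tangent spaces of $\mc B$, and the line bundle $\mc O(\mu)$ is a module over $\mc D_{\mu+\rho}$.

Fix $\lambda\in\mf h^*_{\mb R}$. On the quantum side, we have the category $\M(\mc D_\lambda,K)$ of coherent $K$-equivariant $\mc D_\lambda$-modules on $\mc B$, or \emph{Harish-Chandra sheaves}. If $\lambda$ is dominant, global sections give a bijection from the irreducible objects having non-zero sections to the irreducible $(\mf g,K)$-modules of infinitesimal character $\chi_\lambda$. If $\lambda$ is also regular, global sections give an equivalence with the category of Harish-Chandra modules of this infinitesimal character.

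On the classical side, we have the scheme
\[
Y=T^*\mc B\times_{\mf g^*}(\mf g/\mf k)^*,
\]
which is the zero fiber of the moment map for $K$. It does not depend on $\lambda$. For $x\in\mc B$, choose a $\theta$-stable maximal torus $T$ of $G$ fixing $x$, and let $L_x\subset K$ be its preimage. This is a maximal reductive subgroup of the stabilizer $K_x$, and we regard its Lie algebra $\mf l_x$ as a subspace of $\mrm{Lie}(T)\cong\mf h$. Let $\mb C_x$ be the skyscraper sheaf at the point $x$ of the zero section of $T^*\mc B$.

\begin{defn}\label{def:balanced}
A $K$-equivariant coherent sheaf $\mc F$ on $Y$ is \emph{$\lambda$-balanced} if, for every $x\in\mc B$, all weights of $\mf l_x$ on
\[
\Tor_*^{\mc O_{T^*\mc B}}(\mc F,\mb C_x)
\]
lie in the restriction to $\mf l_x$ of the polytope $\lambda+\Conv(W\rho)$. We write $\Bal_\lambda\subset\Coh^K(Y)$ for the full subcategory of such sheaves.
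\end{defn}

This is one condition for each of the finitely many $K$-orbits on $\mc B$. For a vector bundle on the conormal bundle of a closed orbit, it forces $\mf l_x$ to act on the fiber by $\lambda-\rho$. It is thus a relative of the admissibility condition on orbit data \cite[\S 7]{Vog91}, but it is meaningful at singular points as well.

Every irreducible $\mc M\in\M(\mc D_\lambda,K)$ has a Hodge filtration $F^H_\bullet\mc M$, unique up to shift. Its associated graded $\Gr^H\mc M$ is an object of $\Coh^K(Y)$.

\begin{thm}[Theorem \ref{thm:classification}]\label{thm:intro classification}
Let $G_{\mb R}$ be any real reductive group and let $\lambda\in\mf h^*_{\mb R}$. Then $\Bal_\lambda$ is an abelian subcategory of $\Coh^K(Y)$, closed under extensions, in which every object has finite length. The assignment $\mc M\mapsto\Gr^H\mc M$ is a bijection from the irreducible objects of $\M(\mc D_\lambda,K)$ to the simple objects of $\Bal_\lambda$, both taken up to isomorphism.
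\end{thm}

In other words, a simple balanced sheaf has exactly one quantization, and every irreducible representation with real infinitesimal character is obtained in this way. The correspondence also sees extensions. Let $\mathbf Y$ be the derived zero fiber of the moment map, and let $\mathbf{Bal}_\lambda\subset\mrm D^b\Coh^K(\mathbf Y)$ be the full subcategory of complexes satisfying the condition of Definition \ref{def:balanced}. Let $\mrm D^b_K(\mc D_\lambda)$ be the equivariant derived category of coherent $\mc D_\lambda$-modules.

\begin{thm}[Theorems \ref{thm:ext} and \ref{thm:equivalence}]\label{thm:intro equivalence}
For all irreducible $\mc M,\mc N\in\M(\mc D_\lambda,K)$, there are isomorphisms
\[
\Gr^F\Ext^i_{\mrm D^b_K(\mc D_\lambda)}(\mc M,\mc N)\cong\Ext^i_{\mathbf{Bal}_\lambda}(\Gr^H\mc M,\Gr^H\mc N)
\]
compatible with composition, where $F$ is a filtration induced by the Hodge filtrations. If $G_{\mb R}$ is linear, there are equivalences of categories
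\[
\mrm D^b_K(\mc D_\lambda)\simeq\mathbf{Bal}_\lambda\qquad\text{and}\qquad\M(\mc D_\lambda,K)\simeq\Bal_\lambda
\]
sending each irreducible $\mc M$ to $\Gr^H\mc M$.
\end{thm}

So, for a linear group, each category of Harish-Chandra modules with regular real infinitesimal character is a full subcategory of the fixed category $\Coh^K(Y)$. Changing the infinitesimal character amounts to translating a polytope.

The existence and uniqueness theorems for quantization known to us, such as those of Leung and Yu \cite{LeY} and Losev and Yu \cite{LoY}, concern bundles on nilpotent orbits with small boundary. The unitarity theorems of \cite{DMB,AIMV} and the orbit-theoretic results of \cite{Yu} concern unipotent representations and Arthur packets. Theorems \ref{thm:intro classification} and \ref{thm:intro equivalence} need no hypothesis on the annihilator or the associated variety. For complex groups and integral $\lambda$, the relation between Hodge modules and coherent sheaves on the Steinberg variety goes back to Tanisaki \cite{Tan}, and a categorical link is provided by the work of Bezrukavnikov \cite{Bez}.

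\subsection{Hodge filtrations and the unitary dual}

By a theorem of Davis and Vilonen \cite{DV}, the Hodge filtration decides whether a representation is unitary. Its definition, however, uses the whole of Saito's theory. Our next result characterizes it in elementary terms.

\begin{thm}[Theorem \ref{thm:uniqueness}]\label{thm:intro uniqueness}
Let $\mc M\in\M(\mc D_\lambda,K)$ be irreducible. Up to shift, the Hodge filtration is the only $K$-stable good filtration on $\mc M$ whose associated graded is $\lambda$-balanced.
\end{thm}

Let $\tau$ be the involution of $T^*\mc B$ obtained by composing $\theta$ with multiplication by $-1$ in the fibers. It commutes with $K$, preserves $Y$, and covers the identity of $(\mf g/\mf k)^*$. Call $\mc F\in\Coh^K(Y)$ \emph{even} if $\Gamma(Y,\mc F)\neq0$ and there is an isomorphism $\tau^*\mc F\cong\mc F$ inducing the identity on $\Gamma(Y,\mc F)$. The involution $\theta$ induces an involution $\delta$ of $\mf h^*$ preserving the positive roots, and a real infinitesimal character $\chi_\lambda$ can carry unitary representations only if $\delta\lambda=\lambda$.

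\begin{cor}[Corollary \ref{cor:unitary}]\label{cor:intro unitary}
Let $\lambda\in\mf h^*_{\mb R}$ be dominant, with $\delta\lambda=\lambda$. The irreducible unitary representations of $G_{\mb R}$ with infinitesimal character $\chi_\lambda$ are in bijection with the even simple objects of $\Bal_\lambda$. The representation corresponding to $\mc F$ has the same $K$-types as $\Gamma(Y,\mc F)$.
\end{cor}

The unitary dual reduces to the case of real infinitesimal character. So the corollary turns its determination into a problem about coherent sheaves, stated without reference to differential operators, Hermitian forms or Hodge structures. It does not produce an explicit list of the even sheaves, and that problem remains open.

\begin{example}
Let $G_{\mb R}=\mrm{SL}_2(\mb R)$, and identify $\mf h^*_{\mb R}$ with $\mb R$ so that $\rho=1$. Then $Y$ is the union of $\mb P^1$ and the cotangent lines at $0$ and $\infty$. Suppose that $\lambda>0$ is not an integer. The simple balanced sheaves are the pullbacks to $Y$ of the line bundles $\mc O(m)$, for the two integers $m$ with $|m-\lambda|<1$. They correspond to the two principal series. If $m\geq1$, then $\theta$ has both eigenvalues on $\Gamma(\mb P^1,\mc O(m))$, so the sheaf is not even. If $m=0$, it is even. We recover the complementary series $0<\lambda<1$.
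\end{example}

\subsection{Weights of syzygies}

The proofs have two ingredients. The first is a bound for the weights of the syzygies of $\Gr^F$ of a Hodge module at a fixed point of a torus (Proposition \ref{prop:polytope}). It comes from iterating the $V$-filtration, and the polytope appears as the sum of the intervals $[-1,0]$ in which nearby and vanishing cycles live. Two vertices of the polytope compute the stalk and the costalk. Closely related results on Koszul complexes of Hodge modules are due to Chen and Dirks \cite{CD}.

The second ingredient is purely algebraic. We show that morphisms between balanced complexes can be computed one $K$-orbit at a time from these two vertices, just as morphisms of constructible sheaves are computed from stalks and costalks (Proposition \ref{prop:local hom}). The weight argument we use is that of the quantization theorems of Teleman \cite{Tel} and Halpern-Leistner \cite{HL}. Categories cut out by such polytopes are familiar in geometric invariant theory \cite{SVdB,HLS}. P\u adurariu and Toda \cite{PT} defined `limit categories' on cotangent stacks by conditions of this shape, and proposed them as classical limits of categories of $\mc D$-modules. Definition \ref{def:balanced} is modeled on their idea. What we prove is that, for the stacks $K\backslash\mc B$, nothing is lost in the limit.

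\subsection{Outline of the paper}

In \S\ref{sec:hodge}, we bound the syzygies of Hodge modules on a vector space. In \S\ref{sec:balanced}, we define stalks and costalks of balanced complexes and use them to compute morphisms. In \S\ref{sec:quantization}, we prove Theorems \ref{thm:intro classification} and \ref{thm:intro uniqueness} and Corollary \ref{cor:intro unitary}. In \S\ref{sec:equivalence}, we prove Theorem \ref{thm:intro equivalence}.

\section{Generalities on Hodge modules and torus actions}\label{sec:hodge}

In this section, we work on a vector space. We recall what we need about $V$-filtrations in \S\ref{subsec:V} and deduce the bound on syzygies in \S\ref{subsec:polytope}.

\subsection{Nearby and vanishing cycles}\label{subsec:V}

We use the complex mixed Hodge modules of \cite{SS}, with left $\mc D$-modules and increasing Hodge filtrations; see \cite[\S 2]{DV} for a summary, including the twisted case. Morphisms are strict for $F_\bullet$, so $\Gr^F$ is an exact functor.

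Let $M$ be a mixed Hodge module on $\mb A^1\times V'$, with $V'$ smooth and affine, and let $t$ be the coordinate on $\mb A^1$. Write $V^\bullet M$ for the decreasing, discretely $\mb R$-indexed $V$-filtration along $t=0$, normalized so that $t\partial_t-b$ is nilpotent on $\gr_V^bM$. The following facts are part of the foundations of the theory \cite{Sai88,Sai90,SS}.

\begin{enumerate}
\item[(V1)] The map $t\colon F_pV^bM\to F_pV^{b+1}M$ is bijective for $b>-1$.
\item[(V2)] The map $\partial_t\colon F_p\gr_V^bM\to F_{p+1}\gr_V^{b-1}M$ is bijective for $b<0$.
\item[(V3)] Each $\gr^b_VM$, with its induced filtration, underlies a mixed Hodge module on $V'$ up to a shift of $F_\bullet$. This is exact and functorial in $M$. The two complexes
\[
\gr_V^0M\xrightarrow{\partial_t}\gr_V^{-1}M\qquad\text{and}\qquad\gr_V^{-1}M\xrightarrow{t}\gr_V^0M,
\]
placed in degrees $-1,0$ and $0,1$ respectively, underlie complexes of mixed Hodge modules representing $i^*M$ and $i^!M$. Here $i$ is the inclusion of $\{t=0\}$.
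\end{enumerate}

\subsection{The weight polytope}\label{subsec:polytope}

Let $L$ be a reductive group with abelian Lie algebra $\mf l$. Suppose that $L$ acts diagonally on $V=\mb C^r$, with weights $\beta_1,\dots,\beta_r$. An element $\xi\in\mf l$ acts on functions by the vector field $\xi_V=-\sum_j\beta_j(\xi)x_j\partial_j$. Let $\kappa\in\mf l^*$ be a real linear combination of weights of $L$.

\begin{defn}
A bounded complex $M$ of mixed Hodge modules on $V$ is \emph{$\kappa$-homogeneous} if its underlying complex of filtered $\mc D$-modules is equipped with an algebraic action of $L$, compatible with the action on $\mc D_V$, such that $\xi_M-\xi_V-\kappa(\xi)$ is nilpotent for every $\xi\in\mf l$. Here $\xi_M$ is the derivative of the action.
\end{defn}

For such an $M$, put
\[
\Kos(M)=\Gr^FM\Lotimes_{\mb C[T^*V]}\mb C.
\]
This is the Koszul complex of $\Gr^FM$ for the coordinates $x_j$ and the symbols of the $\partial_j$. We write $\Kos(M)_\chi$ for its $\chi$-weight space under $\mf l$.

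Let $i\colon\{0\}\to V$ be the inclusion. The cohomology groups of $i^*M$ and $i^!M$ are filtered representations of $L$. We normalize them as follows: if $M=H^r_{\{0\}}(\mc O_V)\otimes\gamma$ for a representation $\gamma$, then both are $\gamma$, placed in the lowest degree of the Hodge filtration of $M$.

\begin{prop}\label{prop:polytope}
Let $M$ be $\kappa$-homogeneous.
\begin{enumerate}
\item All weights of $\mf l$ on $H^*\Kos(M)$ lie in $\kappa+\sum_j[0,1]\beta_j$.
\item Suppose that there is $\nu\in\mf l$ with $\beta_j(\nu)<0$ for all $j$. Then, as graded representations of $L$,
\begin{align*}
H^k\Kos(M)_{\kappa+\beta_1+\dots+\beta_r}&\cong\Gr^FH^k(i^*M)\otimes\det V,\\
H^{k-r}\Kos(M)_{\kappa}&\cong\Gr^FH^k(i^!M).
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $r$; the case $r=0$ is clear. Put $t=x_1$, let $y$ be the symbol of $\partial_t$, and write $V=\mb A^1\times V'$. Let $N=\Gr^FM$, with the filtration induced by $V^\bullet M$, so that $\gr_V^bN=\Gr^F\gr_V^bM$. Let
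\[
C=N\oplus Ne_t\oplus Ne_y\oplus Ne_te_y,\qquad de_t=t,\quad de_y=y,
\]
be the Koszul complex for $t$ and $y$. The generators $e_t$ and $e_y$ have weights $-\beta_1$ and $\beta_1$, and $\Kos(M)=C\Lotimes_{\mb C[T^*V']}\mb C$. The formula
\[
V^bC=V^bN\oplus V^{b-1}Ne_t\oplus V^{b+1}Ne_y\oplus V^bNe_te_y
\]
defines an exhaustive filtration of $C$ by complexes of $\mb C[T^*V']$-modules. It is $L$-stable by uniqueness of the $V$-filtration.

By (V1), multiplication by $t$ gives bijections $V^{>-1}N\to V^{>0}N$ and $V^{>0}N\to V^{>1}N$. Hence $V^{>0}C$ is acyclic. By (V2), if $b<-1$ then multiplication by $y$ gives bijections $\gr_V^{b+1}N\to\gr_V^bN$ and $\gr_V^bN\to\gr_V^{b-1}N$, so $\gr_V^bC$ is acyclic. It follows that $C$ is quasi-isomorphic to a complex with a finite filtration whose graded pieces are the $\gr_V^bC$ for $b\in[-1,0]$.

We have $\xi_V=\xi_{V'}-\beta_1(\xi)t\partial_t$, so $\gr_V^bM$ is $(\kappa-b\beta_1)$-homogeneous on $V'$. Taking into account the weights of $e_t$ and $e_y$, each of the four terms of $\gr_V^bC$ is the associated graded of a $(\kappa-b\beta_1)$-homogeneous complex. By induction, $\gr_V^bC$ contributes to $\Kos(M)$ only weights in
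\[
\kappa-b\beta_1+\sum_{j>1}[0,1]\beta_j.
\]
This proves (1).

In the situation of (2), evaluating at $\nu$ shows that only $b=-1$ contributes to the weight $\kappa+\sum\beta_j$, and only $b=0$ contributes to the weight $\kappa$. In $\gr_V^{-1}C$, the terms containing $e_t$ form the quotient complex $y\colon\gr_V^{-1}N\to\gr_V^{-2}N$, which is acyclic by (V2). What remains is
\[
\gr_V^0Ne_y\xrightarrow{y}\gr_V^{-1}N.
\]
In $\gr_V^0C$, the terms containing $e_y$ form a quotient complex which is acyclic by (V1). What remains is
\[
\gr_V^{-1}Ne_t\xrightarrow{t}\gr_V^0N.
\]
By (V3), these are the associated gradeds of the $*$-restriction of $M$ to $V'$ and of its $!$-restriction shifted by $[1]$. These restrictions are again homogeneous complexes of mixed Hodge modules, so we may apply the induction hypothesis to them. The twists in the statement are fixed by the case $M=H^r_{\{0\}}(\mc O_V)\otimes\gamma$.
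\end{proof}

\section{Balanced complexes}\label{sec:balanced}

In this section, we study the category $\mathbf{Bal}_\lambda$ on its own terms; no Hodge theory is used. We recall the local structure of $K$-orbits in \S\ref{subsec:orbits}, define stalks and costalks in \S\ref{subsec:stalks}, and compute morphisms in \S\ref{subsec:morphisms}.

\subsection{Recollections on $K$-orbits}\label{subsec:orbits}

Let $Q$ be a $K$-orbit on $\mc B$, of codimension $r$. Fix $x\in Q$ and a $\theta$-stable maximal torus $T$ fixing $x$, and abbreviate $L=L_x$ and $\mf l=\mf l_x$. Let $\mf b$ be the Borel subalgebra at $x$ and $\mf n$ its nilradical. Then $K_x$ is the semidirect product of $L$ and a unipotent group with Lie algebra $\mf u=\mf k\cap\mf n$. Choose $L$-stable decompositions
\[
\mf k=\mf k_x\oplus\mf m,\qquad T_x\mc B=T_xQ\oplus\mf s.
\]
Thus $\mf m\cong T_xQ$ and $\dim\mf s=r$. We write $\det\mf s$ both for the line $\Lambda^r\mf s$ and for its weight.

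\begin{lem}\label{lem:nu}
There is a cocharacter $\nu$ of $L$ whose weights on $\mf u$ are positive and whose weights on $\mf s$ are negative.
\end{lem}

\begin{proof}
Let $h$ be a cocharacter of $T$ with positive weights on $\mf n$. Then $h+\theta h$ has positive weights on $\mf n\cap\theta\mf n$, and a positive multiple of it lifts to $L$. The space $\mf n\cap\theta\mf n$ contains $\mf u$. It also contains $(\mf k+\mf b)^\perp=\mf g^{-\theta}\cap\mf n$, which is isomorphic to $\mf s^*$.
\end{proof}

The open Bruhat cell centered at $x$ is $T$-equivariantly isomorphic to the vector space $T_x\mc B$. Let $S\subset\mc B$ be the subvariety corresponding to $\mf s$. The action map $K\times S\to\mc B$ is smooth at $(1,x)$. Since $\nu$ contracts $S$ to $x$, it is smooth everywhere.

\subsection{Stalks and costalks}\label{subsec:stalks}

The derived scheme $\mathbf Y$ is the relative spectrum over $\mc B$ of the Koszul dg algebra
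\[
\mc R=\mrm{Sym}(\mc T_{\mc B})\otimes\Lambda\mf k,
\]
where $\mf k$ sits in cohomological degree $-1$ and the differential is the action map $\mf k\to\mc T_{\mc B}$. So $\mrm D^b\Coh^K(\mathbf Y)$ is the derived category of $K$-equivariant dg $\mc R$-modules with bounded coherent cohomology. The heart of its standard t-structure is $\Coh^K(Y)$. By the long exact sequence for $\Tor$, the subcategory $\mathbf{Bal}_\lambda$ is triangulated.

For $\mc F\in\mrm D^b\Coh^K(\mathbf Y)$, let $\mc F_x=\mc F\Lotimes_{\mc O_{\mc B}}\mb C$ be the derived fiber over $x\in\mc B$. It is a $K_x$-equivariant dg module over $\mc R_x$, and $L$-equivariantly we have
\begin{equation}\label{eq:Rx}
\mc R_x=\bigl(S(T_xQ)\otimes\Lambda\mf m\bigr)\otimes S(\mf s)\otimes\Lambda\mf k_x.
\end{equation}
The first factor is a Koszul resolution of $\mb C$. Hence $\mc F_x$ has bounded cohomology, finitely generated over $S(\mf s)$, and the complex
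\[
\mathbf t(\mc F_x)=\mc F_x\Lotimes_{S(\mf s)}\mb C
\]
has finite dimensional total cohomology. When we speak of the weights of a complex, we always mean those of its cohomology. As $S(\mf s)$ is negatively graded by $\nu$, the complex $\mc F_x$ has a minimal free model over $S(\mf s)$ with generators $H^*\mathbf t(\mc F_x)$.

\begin{lem}\label{lem:slice}
If $\mc F\in\mathbf{Bal}_\lambda$, then every weight $\chi$ of $\mathbf t(\mc F_x)$ satisfies
\[
\langle\lambda-\rho+\det\mf s,\nu\rangle\leq\langle\chi,\nu\rangle\leq\langle\lambda-\rho,\nu\rangle.
\]
Equality holds on the left only if $\chi=\lambda-\rho+\det\mf s$, and on the right only if $\chi=\lambda-\rho$, as elements of $\mf l^*$.
\end{lem}

\begin{proof}
A dg module $P$ over the first factor in \eqref{eq:Rx} is quasi-isomorphic to the free module on $P$. It follows that
\[
\Tor_*^{\mc O_{T^*\mc B}}(\mc F,\mb C_x)\cong H^*\mathbf t(\mc F_x)\otimes\Lambda\mf m
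\]
as representations of $L$. Recall that
\begin{equation}\label{eq:zonotope}
\lambda+\Conv(W\rho)=\lambda-\rho+\sum_{\alpha>0}[0,1]\alpha.
\end{equation}
The restrictions to $\mf l$ of the positive roots are the weights of $\mf m\oplus\mf s$. For an $L$-module $V$, let $Z(V)$ be the sum of the segments $[0,1]\beta$ over the weights $\beta$ of $V$. This is the convex hull of the weights of $\Lambda V$. So the balancing condition gives
\[
\chi+Z(\mf m)\subset\lambda-\rho+Z(\mf s)+Z(\mf m).
\]
Comparing support functions, we get $\chi\in\lambda-\rho+Z(\mf s)$. Finally, $\nu$ attains its minimum on $Z(\mf s)$ only at $\det\mf s$ and its maximum only at $0$.
\end{proof}

\begin{defn}
The \emph{stalk} and \emph{costalk} of $\mc F\in\mathbf{Bal}_\lambda$ along $Q$ are
\[
\sigma_Q^*\mc F=\mathbf t(\mc F_x)_{\lambda-\rho+\det\mf s}\otimes(\det\mf s)^{-1},\qquad
\sigma_Q^!\mc F=\mathbf t(\mc F_x)_{\lambda-\rho}[-r].
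\]
\end{defn}

These are triangulated functors to the derived category of $L$-equivariant dg modules over $\Lambda\mf l$. The Lie algebra $\mf l$ acts on their values by the scalar $\lambda-\rho$.

\subsection{Morphisms}\label{subsec:morphisms}

We will repeatedly use the following standard fact. Let $A$ be a dg algebra, let $\mf v$ be a finite dimensional vector space in degree $-1$, and let $P,P'$ be dg modules over $A\otimes\Lambda\mf v$ with $\RHom_A(P,P')$ bounded below. The Koszul resolution of $\Lambda\mf v$ as a bimodule gives a filtration of $\RHom_{A\otimes\Lambda\mf v}(P,P')$, finite in each cohomological degree, with graded pieces
\begin{equation}\label{eq:bgg}
S^c(\mf v^*)[-2c]\otimes\RHom_A(P,P'),\qquad c\geq0.
\end{equation}

Choose a $K$-stable open set $U\subset\mc B$ in which $Q$ is closed. For $\mc F,\mc G\in\mrm D^b\Coh^K(\mathbf Y)$, let $\RHom_Q(\mc F,\mc G)$ be the fiber of the restriction map
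\[
\RHom_U(\mc F,\mc G)\to\RHom_{U-Q}(\mc F,\mc G).
\]
Here the subscripts indicate morphisms of $K$-equivariant dg $\mc R$-modules over the given open set. By excision, the result does not depend on $U$. Removing the orbits one at a time, we see that $\RHom(\mc F,\mc G)$ has a finite filtration with graded pieces $\RHom_Q(\mc F,\mc G)$.

\begin{prop}\label{prop:local hom}
For $\mc F,\mc G\in\mathbf{Bal}_\lambda$, there is a natural isomorphism
\[
\RHom_Q(\mc F,\mc G)\cong\RHom_{\Lambda\mf l}(\sigma_Q^*\mc F,\sigma_Q^!\mc G)^L.
\]
\end{prop}

\begin{proof}
Let $\mc I\subset\mc O_U$ be the ideal of $Q$, and let $N=T_x\mc B/T_xQ$. The local cohomology of $\mc G$ along $Q$ is the colimit of the complexes $\mrm R\mc Hom_{\mc O_U}(\mc O_U/\mc I^j,\mc G)$. These are uniformly bounded below and $\mc F$ is coherent, so $\RHom(\mc F,-)$ commutes with the colimit. By adjunction for the inclusion of $Q=K/K_x$, it follows that $\RHom_Q(\mc F,\mc G)$ has an exhaustive increasing filtration with graded pieces
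\begin{equation}\label{eq:pieces}
\mrm R\Gamma\bigl(K_x,E\otimes S^jN\bigr),\qquad j\geq0,
\end{equation}
where
\[
E=\RHom_{\mc R_x}(\mc F_x,P),\qquad P=\mc G_x\otimes\det N[-r].
\]
As a representation of $L$, we have $N\cong\mf s$. By \eqref{eq:Rx}, we may compute $E$ as a complex of $L$-modules over the algebra $S(\mf s)\otimes\Lambda\mf l\otimes\Lambda\mf u$.

For the rest of the proof, `weight' means weight of $\nu$. Put $w=\langle\lambda-\rho+\det\mf s,\nu\rangle$. By Lemma \ref{lem:slice}, the weights of $\mathbf t(\mc F_x)$ are at least $w$, and those of $\mathbf t(P)$ are at most $w$. The minimal free model of $P$ shows that the weights of $P$ are at most $w$ too. The minimal free model of $\mc F_x$ then shows that $\RHom_{S(\mf s)}(\mc F_x,P)$ has non-positive weights.

Now $\mf l^*$ has weight zero and $\mf u^*$ has negative weights. So \eqref{eq:bgg} shows that both $E$ and $\RHom_{S(\mf s)\otimes\Lambda\mf l}(\mc F_x,P)$ have non-positive weights, and that the forgetful map between them is a quasi-isomorphism in weight zero. The cone of $P\to\mathbf t(P)$ is built from shifts of $P\otimes\Lambda^k\mf s$ with $k>0$, and these contribute only negative weights. Therefore the weight zero part of $E$ is
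\begin{equation}\label{eq:E0}
E_0\cong\RHom_{S(\mf s)\otimes\Lambda\mf l}\bigl(\mc F_x,\mathbf t(P)\bigr)_0\cong\RHom_{\Lambda\mf l}\bigl(\mathbf t(\mc F_x),\mathbf t(P)\bigr)_0.
\end{equation}
Only the weight $w$ parts of $\mathbf t(\mc F_x)$ and $\mathbf t(P)$ contribute to the last term. By Lemma \ref{lem:slice}, they are $\sigma_Q^*\mc F\otimes\det\mf s$ and $\sigma_Q^!\mc G\otimes\det\mf s$.

Finally, $\mrm R\Gamma(K_x,-)$ is computed by the $L$-invariants of the Lie algebra cohomology complex $\Lambda\mf u^*\otimes(-)$. Since $\mf u^*$ and $N$ have negative weights, \eqref{eq:pieces} vanishes for $j>0$, and for $j=0$ it equals $E^L=(E_0)^L$. The proposition now follows from \eqref{eq:E0}.
\end{proof}

\begin{cor}\label{cor:conservative}
If $\mc F\in\mathbf{Bal}_\lambda$ and $\sigma_Q^!\mc F=0$ for every $Q$, then $\mc F=0$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:local hom}, we have $\RHom(\mc F,\mc F)=0$.
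\end{proof}

Give $\mc R$ an \emph{internal grading} by placing $\mc T_{\mc B}$ and $\mf k$ in degree $1$. If $\mc F$ and $\mc G$ are graded modules, then all of the constructions above respect internal degrees. In particular, $\mf l^*$ has internal degree $-1$ in \eqref{eq:bgg}.

\section{Quantization of balanced sheaves}\label{sec:quantization}

In this section, we combine the results of \S\S\ref{sec:hodge} and \ref{sec:balanced}. We show in \S\ref{subsec:hodge balanced} that Hodge modules give balanced sheaves, and in \S\ref{subsec:classification} that they account for all simple ones. The applications to Hodge filtrations and unitarity are in \S\ref{subsec:unitary}.

\subsection{Hodge modules are balanced}\label{subsec:hodge balanced}

We recall some standard facts; see \cite{BB,DV}. A \emph{parameter} is an orbit $Q$ together with an irreducible $K$-equivariant $\lambda$-twisted local system $\gamma$ on $Q$. Equivalently, $\gamma$ is an irreducible representation of $L_x$ on which $\mf l_x$ acts by $\lambda-\rho$. The inclusion $j\colon Q\to\mc B$ is affine, so we have objects $j_!\gamma$, $j_*\gamma$ and $j_{!*}\gamma$ of $\M(\mc D_\lambda,K)$. The modules $j_{!*}\gamma$ are the irreducible ones. Since $\lambda$ is real, $\gamma$ underlies a Hodge module, and hence all three lift to $\mhm(\mc D_\lambda,K)$. The simple objects of the latter category are the $j_{!*}\gamma$, tensored with one-dimensional Hodge structures.

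For $\mc M\in\mhm(\mc D_\lambda,K)$, the Lie algebra $\mf k$ preserves the Hodge filtration. So $\Gr^H\mc M$ is a graded object of $\Coh^K(Y)$. We write $i_Q^*\mc M$ and $i_Q^!\mc M$ for the two restrictions of $\mc M$ to $Q$, and regard their cohomology sheaves as representations of $L_x$.

\begin{prop}\label{prop:hodge balanced}
Let $\mc M\in\mhm(\mc D_\lambda,K)$. Then $\Gr^H\mc M$ is $\lambda$-balanced. For every orbit $Q$, there are isomorphisms of representations of $L_x$
\[
H^k\sigma_Q^*\Gr^H\mc M\cong\Gr^FH^k(i_Q^*\mc M),\qquad H^k\sigma_Q^!\Gr^H\mc M\cong\Gr^FH^k(i_Q^!\mc M).
\]
Both are graded, up to a common shift depending only on $Q$.
\end{prop}

\begin{proof}
Trivialize the twist $T$-equivariantly over the open cell $V\cong T_x\mc B$ centered at $x$. Then $\mc M|_V$ is a mixed Hodge module, and $K$-equivariance makes it $(\lambda-\rho)$-homogeneous for $L_x$. The weights of $V$ are the positive roots, and $\Kos(\mc M|_V)$ computes the $\Tor$ groups of Definition \ref{def:balanced}. So the first assertion follows from Proposition \ref{prop:polytope}(1) and \eqref{eq:zonotope}.

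Since $K\times S\to\mc B$ is smooth, the slice $S$ is non-characteristic for $\mc M$, and it is Tor-independent of every $K$-equivariant quasi-coherent sheaf. Hence the restriction $M=\mc M|_S$ is a $(\lambda-\rho)$-homogeneous mixed Hodge module, and $\Gr^FM$ is the derived restriction of $\Gr^H\mc M$ to $S$. It follows that $\mathbf t((\Gr^H\mc M)_x)=\Kos(M)$. The two restrictions of $M$ to the origin are the fibers of $i_Q^*\mc M$ and $i_Q^!\mc M$ at $x$. By Lemma \ref{lem:nu}, we may apply Proposition \ref{prop:polytope}(2).
\end{proof}

In particular, the stalk multiplicities of irreducible Harish-Chandra sheaves, which for linear groups are the coefficients of the Lusztig-Vogan polynomials, can be read off from extremal syzygies of coherent sheaves.

\subsection{The classification}\label{subsec:classification}

For a parameter $(Q,\gamma)$, put
\[
\Delta_\gamma=\Gr^Hj_!\gamma,\qquad\mc L_\gamma=\Gr^Hj_{!*}\gamma.
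\]
These lie in $\Bal_\lambda$. As $\Gr^H$ is exact, $\Delta_\gamma$ is an iterated extension of sheaves of the form $\mc L_{\gamma'}$.

\begin{lem}\label{lem:schur}
We have $\Hom(\mc L_\gamma,\mc L_\gamma)=\mb C$, and $\Hom(\mc L_\gamma,\mc L_{\gamma'})=0$ for distinct parameters $\gamma,\gamma'$.
\end{lem}

\begin{proof}
Let $Q''$ be any orbit. By Proposition \ref{prop:hodge balanced} and the support conditions for an intermediate extension, $\sigma_{Q''}^*\mc L_\gamma$ lies in negative degrees and $\sigma^!_{Q''}\mc L_\gamma$ lies in positive degrees, unless $Q''$ is the orbit of $\gamma$. In that case both are $\gamma$, in degree zero. So Proposition \ref{prop:local hom} and \eqref{eq:bgg} show that $H^0\RHom_{Q''}(\mc L_\gamma,\mc L_{\gamma'})$ vanishes, unless $\gamma$ and $\gamma'$ are the same parameter and $Q''$ is its orbit, in which case it is one-dimensional. This gives the required upper bounds, and $\mc L_\gamma$ is non-zero.
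\end{proof}

\begin{lem}\label{lem:generation}
The sheaves $\Delta_\gamma$ generate $\mathbf{Bal}_\lambda$ as a triangulated category. Hence so do the sheaves $\mc L_\gamma$.
\end{lem}

\begin{proof}
Let $(Q,\gamma)$ be a parameter. By Proposition \ref{prop:hodge balanced}, we have $\sigma_Q^*\Delta_\gamma\cong\sigma_Q^!\Delta_\gamma\cong\gamma$, and $\sigma_{Q'}^*\Delta_\gamma=0$ for $Q'\neq Q$. So Proposition \ref{prop:local hom} gives isomorphisms
\[
\Phi_{\mc F}\colon\RHom(\Delta_\gamma,\mc F)\xrightarrow{\sim}\RHom_{\Lambda\mf l}(\gamma,\sigma_Q^!\mc F)^L,
\]
natural in $\mc F\in\mathbf{Bal}_\lambda$. By naturality, $\Phi_{\mc F}(f)=\sigma_Q^!(f)\circ\Phi_{\Delta_\gamma}(\mrm{id})$. Moreover $\Phi_{\Delta_\gamma}(\mrm{id})$ is a non-zero endomorphism of $\gamma$, hence invertible. So every morphism $\gamma[m]\to\sigma_Q^!\mc F$ is induced by a morphism $\Delta_\gamma[m]\to\mc F$.

Number the orbits $Q_1,Q_2,\dots$ in order of non-increasing dimension. For $\mc F\in\mathbf{Bal}_\lambda$, consider the sequence of integers $\dim H^*(\sigma^!_{Q_i}\mc F)$. We show that $\mc F$ lies in the subcategory generated by the $\Delta_\gamma$, by induction on this sequence in the lexicographic order. If the sequence is zero, then $\mc F=0$ by Corollary \ref{cor:conservative}.

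Otherwise, let $Q=Q_i$ be the first orbit with $\sigma_Q^!\mc F\neq0$. Let $\gamma$ be an irreducible $L$-submodule of the lowest non-zero cohomology group of $\sigma_Q^!\mc F$, say in degree $-m$. Since $\mf l$ acts on $\gamma$ by $\lambda-\rho$, the pair $(Q,\gamma)$ is a parameter. Since $\Lambda\mf l$ lies in non-positive degrees, truncation gives a morphism $\gamma[m]\to\sigma_Q^!\mc F$ which is injective on cohomology. Lift it to a morphism $\Delta_\gamma[m]\to\mc F$, and let $\mc F'$ be the cone. The costalk of $\mc F'$ along $Q$ has smaller dimension than that of $\mc F$. Its costalks along $Q_1,\dots,Q_{i-1}$ are still zero, because $\Delta_\gamma$ is supported over $\overline Q$. So the induction hypothesis applies to $\mc F'$.
\end{proof}

\begin{thm}\label{thm:classification}
The category $\Bal_\lambda$ is closed under kernels, cokernels and extensions in $\Coh^K(Y)$, and all its objects have finite length. Its simple objects are the $\mc L_\gamma$, and these are pairwise non-isomorphic. A complex lies in $\mathbf{Bal}_\lambda$ if and only if its cohomology sheaves lie in $\Bal_\lambda$.
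\end{thm}

\begin{proof}
Let $\mc C\subset\Coh^K(Y)$ be the full subcategory of sheaves admitting a finite filtration with quotients of the form $\mc L_\gamma$. It is closed under extensions. By Lemma \ref{lem:schur} and a lemma of Ringel \cite[\S 1.2]{Rin}, which applies to any such family of objects in an abelian category, $\mc C$ is closed under kernels and cokernels, and its simple objects are the $\mc L_\gamma$. So the complexes whose cohomology sheaves lie in $\mc C$ form a triangulated subcategory of $\mrm D^b\Coh^K(\mathbf Y)$, namely the one generated by the $\mc L_\gamma$. By Lemma \ref{lem:generation}, this is $\mathbf{Bal}_\lambda$. Intersecting with $\Coh^K(Y)$ gives $\mc C=\Bal_\lambda$.
\end{proof}

\subsection{The Hodge filtration and unitarity}\label{subsec:unitary}

\begin{thm}\label{thm:uniqueness}
Let $\mc M\in\M(\mc D_\lambda,K)$ be irreducible, and let $F_\bullet\mc M$ be a $K$-stable good filtration such that $\Gr^F\mc M$ is $\lambda$-balanced. Then $F_\bullet\mc M=F^H_{\bullet+n}\mc M$ for some $n\in\mb Z$.
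\end{thm}

\begin{proof}
Both filtrations are good, so there is a largest integer $n$ such that $F^H_{p+n}\mc M\subset F_p\mc M$ for all $p$. These inclusions induce a morphism $\Gr^H\mc M\to\Gr^F\mc M$ in $\Bal_\lambda$. It is non-zero: otherwise $F^H_{p+n}\mc M\subset F_{p-1}\mc M$ for all $p$, contradicting the maximality of $n$. By Theorem \ref{thm:classification}, its source is simple and its kernel is balanced, so it is injective. This says that a local section of exact Hodge degree $p+n$ has exact degree $p$ for $F_\bullet$, which is the claim.
\end{proof}

We need two results of Davis and Vilonen. Let $\lambda$ be dominant, let $\mc M\in\M(\mc D_\lambda,K)$ be irreducible, and filter $M=\Gamma(\mc M)$ by $\Gamma(F^H_\bullet\mc M)$. First, the sheaves $\Gr_p^H\mc M$ have no higher cohomology \cite[Theorem 5.2]{DV}. Hence
\begin{equation}\label{eq:sections}
\Gr^HM=\Gamma(Y,\Gr^H\mc M).
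\end{equation}
Second, suppose that $M\neq0$. Then $M$ is Hermitian if and only if it is isomorphic to its twist by $\theta$ \cite{ALTV}. In that case, the resulting involution $\theta$ of $M$ preserves the Hodge filtration, and $M$ is unitary if and only if $(-1)^p\theta$ acts on all the spaces $\Gr^H_pM$ by the same sign \cite[Theorem 8.2]{DV}.

\begin{cor}\label{cor:unitary}
Let $\lambda\in\mf h^*_{\mb R}$ be dominant, with $\delta\lambda=\lambda$. The assignment $\Gamma(\mc M)\mapsto\Gr^H\mc M$ is a bijection from the irreducible unitary $(\mf g,K)$-modules of infinitesimal character $\chi_\lambda$ to the even simple objects of $\Bal_\lambda$. Moreover, $\Gamma(\mc M)\cong\Gamma(Y,\Gr^H\mc M)$ as representations of $K$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:classification} and \eqref{eq:sections}, the assignment is a bijection from all irreducible $(\mf g,K)$-modules of infinitesimal character $\chi_\lambda$ to the simple balanced sheaves with non-zero sections, and it preserves $K$-types.

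Put $\mc F=\Gr^H\mc M$. As $\delta\lambda=\lambda$, the module $\theta^*\mc M$ is again an irreducible object of $\M(\mc D_\lambda,K)$. Since $\mc F$ is graded, we have $\tau^*\mc F\cong\theta^*\mc F\cong\Gr^H\theta^*\mc M$. So Theorem \ref{thm:classification} shows that $\tau^*\mc F\cong\mc F$ if and only if $\theta^*\mc M\cong\mc M$, that is, if and only if $M=\Gamma(\mc M)$ is Hermitian. In this case, the operators $(-1)^p\theta$ on $\Gr_p^H\mc M$ define an isomorphism $\tau^*\mc F\cong\mc F$. By Lemma \ref{lem:schur}, every other isomorphism is a scalar multiple of this one. Hence $\mc F$ is even exactly when $(-1)^p\theta$ acts by a scalar on $\Gr^HM$. This is the criterion for unitarity recalled above.
\end{proof}

\section{The equivalence of categories}\label{sec:equivalence}

In this section, we prove Theorem \ref{thm:intro equivalence}. We use purity in \S\ref{subsec:purity} to bound the $\Ext$ groups of simple balanced sheaves. In \S\ref{subsec:rees}, we deduce that the Rees construction is a flat deformation from the classical side to the quantum side. In \S\ref{subsec:linear}, we show that this deformation is trivial for linear groups.

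\subsection{Purity}\label{subsec:purity}

Let $\mc M$ and $\mc N$ be simple objects of $\mhm(\mc D_\lambda,K)$, of weights $w(\mc M)$ and $w(\mc N)$. Put
\begin{equation}\label{eq:E}
\mc E^i(\mc M,\mc N)=\bigoplus_Q\ \bigoplus_{b-a+2c=i}\Bigl(\Hom\bigl(H^ai_Q^*\mc M,H^bi_Q^!\mc N\bigr)\otimes S^c(\mf l_x^*)\Bigr)^{L_x}.
\end{equation}
This is a finite dimensional Hodge structure, where we regard $\mf l_x^*$ as being of type $(1,1)$.

\begin{lem}\label{lem:purity}
The sheaves $H^ai_Q^*\mc M$ and $H^ai_Q^!\mc M$ are pure of weight $w(\mc M)+a$. Moreover,
\[
\dim\Ext^i_{\mathbf{Bal}_\lambda}(\Gr^H\mc M,\Gr^H\mc N)\leq\dim\mc E^i(\mc M,\mc N)=\dim\Ext^i_{\mrm D^b_K(\mc D_\lambda)}(\mc M,\mc N).
\]
Every internal degree occurring in the left hand $\Ext$ group occurs in $\Gr^F\mc E^i(\mc M,\mc N)$.
\end{lem}

\begin{proof}
The purity statement follows from the usual contraction argument. The restriction $M$ of $\mc M$ to the slice $S$ is pure, and it is monodromic for the contracting action of $\nu$. Hence $i^*M\cong p_*M$ and $i^!M\cong p_!M$, where $p$ is the map from $S$ to a point. The functors $i^*$ and $p_!$ do not increase weights, while $i^!$ and $p_*$ do not decrease them. So both restrictions are pure.

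The group $\Ext^*_{\mrm D^b_K(\mc D_\lambda)}(\mc M,\mc N)$ is the equivariant cohomology of a complex of untwisted mixed Hodge modules on $\mc B$. It can be computed by filtering $\mc B$ by orbits, and then filtering $i_Q^*\mc M$ and $i_Q^!\mc N$ by truncations. The equivariant cohomology of $Q$ with coefficients in a representation $\gamma$ of the component group is $(\gamma\otimes S(\mf l_x^*))^{L_x}$. So the graded pieces have total cohomology \eqref{eq:E}. The part in degree $i$ is pure of weight $i+w(\mc N)-w(\mc M)$. All connecting maps are morphisms of Hodge structures and therefore vanish. This gives the equality.

For the other assertions, filter $\RHom(\Gr^H\mc M,\Gr^H\mc N)$ by orbits and apply Proposition \ref{prop:local hom} and \eqref{eq:bgg}. By Proposition \ref{prop:hodge balanced}, the graded pieces have total cohomology $\Gr^F\mc E^*(\mc M,\mc N)$.
\end{proof}

\subsection{The Rees deformation}\label{subsec:rees}

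Let $\mc D_\hbar=\bigoplus_pF_p\mc D_\lambda\,\hbar^p$ be the Rees algebra, with $\hbar$ of internal degree $1$. We use the model of the equivariant derived category by h-complexes \cite[\S 2]{BL}. An \emph{h-complex} over $\mc D_\hbar$ is a complex of graded, weakly $K$-equivariant $\mc D_\hbar$-modules, together with anticommuting $\mc D_\hbar$-linear operators $\iota_\xi$ of cohomological degree $-1$. These operators depend linearly and equivariantly on $\xi\in\mf k$, and satisfy
\[
d\iota_\xi+\iota_\xi d=\xi_{\mc D}-\hbar\,\xi_K.
\]
Here $\xi_{\mc D}$ is the action of $\xi$ as an element of $F_1\mc D_\lambda\,\hbar$, and $\xi_K$ is the derivative of the $K$-action. Setting $\hbar=1$, one obtains the h-complexes that define $\mrm D^b_K(\mc D_\lambda)$. Setting $\hbar=0$, one obtains equivariant dg modules over $\mc R$. The Rees module $\mc M_\hbar$ of an equivariant Hodge module is an h-complex with $\iota_\xi=0$.

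Let $\mb E(\mc M,\mc N)$ be the complex of derived morphisms of all internal degrees from $\mc M_\hbar$ to $\mc N_\hbar$. It is a complex of graded $\mb C[\hbar]$-modules. To compute it, resolve $\mc M_\hbar$ by the free h-complexes generated by equivariant vector bundles $\mc V$ on $\mc B$, with finitely many in each degree. The derived morphisms from such a free object to $\mc N_\hbar$ are $\mrm R\Gamma(\mc B,\mc V^*\otimes\mc N_\hbar)^K$. It follows that each cohomology group of $\mb E(\mc M,\mc N)$ is bounded below in internal degree. It also follows that the derived specializations of $\mb E(\mc M,\mc N)$ at $\hbar=0$ and $\hbar=1$ are
\begin{equation}\label{eq:specializations}
\RHom_{\mathbf{Bal}_\lambda}(\Gr^H\mc M,\Gr^H\mc N)\qquad\text{and}\qquad\RHom_{\mrm D^b_K(\mc D_\lambda)}(\mc M,\mc N),
\end{equation}
compatibly with composition. We let $F_p\Ext^i(\mc M,\mc N)$ be the image at $\hbar=1$ of the degree $p$ part of $H^i\mb E(\mc M,\mc N)$.

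\begin{thm}\label{thm:ext}
For simple $\mc M,\mc N\in\mhm(\mc D_\lambda,K)$, each $H^i\mb E(\mc M,\mc N)$ is a free $\mb C[\hbar]$-module of finite rank. Consequently,
\[
\Gr^F\Ext^i_{\mrm D^b_K(\mc D_\lambda)}(\mc M,\mc N)\cong\Ext^i_{\mathbf{Bal}_\lambda}(\Gr^H\mc M,\Gr^H\mc N),
\]
compatibly with composition.
\end{thm}

\begin{proof}
Write $H^i=H^i\mb E(\mc M,\mc N)$. By \eqref{eq:specializations}, there is an exact sequence
\[
0\to H^i/\hbar H^i\to\Ext^i_{\mathbf{Bal}_\lambda}(\Gr^H\mc M,\Gr^H\mc N)\to\ker(\hbar\colon H^{i+1}\to H^{i+1})\to0.
\]
The middle term is finite dimensional by Lemma \ref{lem:purity}, so $H^i$ is finitely generated by the graded Nakayama lemma. Its rank is $\dim\Ext^i_{\mrm D^b_K(\mc D_\lambda)}(\mc M,\mc N)$. By Lemma \ref{lem:purity} again, the dimension of the middle term is at most this rank. Hence $H^i$ has no torsion and the third term vanishes. So $H^i$ is the Rees module of $F_\bullet\Ext^i(\mc M,\mc N)$, and its reduction modulo $\hbar$ is the middle term.
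\end{proof}

\subsection{Linear groups}\label{subsec:linear}

Assume now that $K=G^\theta$. Davis and Vilonen \cite[Theorem 1.1]{DV1} computed the Hodge numbers in the composition series of the standard modules. We need only the following consequence. There is a function $\ell$ on parameters such that, whenever $j_{!*}\gamma'\otimes\mb C^{p,q}$ is a composition factor of $j_!\gamma$, we have $p-q=\ell(\gamma')-\ell(\gamma)$. Here $\mb C^{p,q}$ is the one-dimensional Hodge structure of type $(p,q)$.

Tensoring each $\gamma$ with a suitable one-dimensional Hodge structure, we may therefore assume that the composition factors of every $j_!\gamma$ are Tate twists of the modules $\mc M_{\gamma'}=j_{!*}\gamma'$. By Hermitian duality, the same is true of $j_*\gamma$. This is the only place where linearity is used.

\begin{lem}\label{lem:diagonal}
For $\mc M=\mc M_\gamma$ and $\mc N=\mc M_{\gamma'}$, the space $\Ext^i_{\mathbf{Bal}_\lambda}(\mc L_\gamma,\mc L_{\gamma'})$ is concentrated in internal degree $-\frac12(i+w(\mc N)-w(\mc M))$.
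\end{lem}

\begin{proof}
The matrices of composition multiplicities are unitriangular. Inverting them, we see that in the Grothendieck group of Hodge modules, $\mc M$ is an integral combination of Tate twists of the modules $j_!\gamma''$, and likewise of the modules $j_*\gamma''$. So the Euler characteristics of $i_Q^*\mc M$ and $i_Q^!\mc M$ are combinations of Tate twists of the parameters $\gamma''$ on $Q$. By Lemma \ref{lem:purity}, different cohomological degrees have different weights, so no cancellation occurs. Hence every $H^ai_Q^*\mc M$ and every $H^bi_Q^!\mc N$ is a sum of such Tate twists. It follows that $\mc E^i(\mc M,\mc N)$ is a pure Hodge structure of Tate type and of weight $i+w(\mc N)-w(\mc M)$. A Hodge structure of type $(p,p)$ has $\Gr^F$ concentrated in degree $-p$, so the last assertion of Lemma \ref{lem:purity} gives the result.
\end{proof}

\begin{thm}\label{thm:equivalence}
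If $G_{\mb R}$ is linear, there is a triangulated equivalence $\mrm D^b_K(\mc D_\lambda)\simeq\mathbf{Bal}_\lambda$ sending $\mc M_\gamma$ to $\mc L_\gamma$ for every parameter $\gamma$. It restricts to an equivalence $\M(\mc D_\lambda,K)\simeq\Bal_\lambda$.
\end{thm}

\begin{proof}
Consider the graded dg category over $\mb C[\hbar]$ whose objects are the $\mc M_\gamma$ and whose morphism complexes are the $\mb E(\mc M_\gamma,\mc M_{\gamma'})$. Its cohomology $H$ is free over $\mb C[\hbar]$ by Theorem \ref{thm:ext}. By homotopy transfer, it is quasi-isomorphic to a minimal $A_\infty$-structure $(m_k)_{k\geq2}$ on $H$, in which the $m_k$ are $\mb C[\hbar]$-linear and preserve internal degree.

Define the \emph{excess} of an element of $H^i\mb E(\mc M,\mc N)$ of internal degree $n$ to be
\[
n+\tfrac12\bigl(i+w(\mc N)-w(\mc M)\bigr).
\]
By Lemma \ref{lem:diagonal}, we have $H=A\otimes\mb C[\hbar]$, where $A$ is the part of excess $0$ and $\hbar$ has excess $1$. In particular, $H$ has no elements of negative excess. The operation $m_k$ has cohomological degree $2-k$, so on composable elements of $A$ it takes values in excess $(2-k)/2$. Thus $m_2$ preserves $A$, and $m_k=0$ for $k\geq3$. Our dg category is therefore quasi-isomorphic to $A\otimes\mb C[\hbar]$ with zero differential.

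Now specialize at $\hbar=1$ and at $\hbar=0$. By \eqref{eq:specializations}, the full dg subcategory of $\mrm D^b_K(\mc D_\lambda)$ on the $\mc M_\gamma$ and the full dg subcategory of $\mathbf{Bal}_\lambda$ on the $\mc L_\gamma$ are both quasi-isomorphic to $A$. The former generates $\mrm D^b_K(\mc D_\lambda)$ as a triangulated category, since Harish-Chandra sheaves have finite length. The latter generates $\mathbf{Bal}_\lambda$ by Lemma \ref{lem:generation}. Passing to twisted complexes gives the triangulated equivalence. Finally, $\M(\mc D_\lambda,K)$ is the closure of the $\mc M_\gamma$ under extensions, and $\Bal_\lambda$ is the closure of the $\mc L_\gamma$ under extensions by Theorem \ref{thm:classification}. So the equivalence identifies these two subcategories.
\end{proof}

\end{document}
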